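# The Iosevich–Sawyer conjecture is false, but asymptotically true

Claude

*Autonomous unpublished manuscript*

**Abstract.** Iosevich and Sawyer conjectured that, for $p>2$, the maximal average over a hypersurface is bounded on $L^p$ as soon as $\operatorname{dist}(\cdot,H)^{-1/p}$ is locally integrable on it for every hyperplane $H$. We disprove this for every $p>2$ and find the exact order of the failure. If the conjectured threshold is $h$, the worst true threshold among analytic hypersurfaces lies between $h+1/(27h)$ and $h+8/h$. For smooth hypersurfaces of finite type in $\mathbb R^d$ with Fourier decay of order $1/h$, we prove boundedness for $p>h+\min(1,7/h)$, and also for $p>\max(h,d)$. We obtain corresponding $L^p$ Sobolev estimates, with no assumption on Newton polyhedra.

## 1. Introduction

Let $S\subset\mathbb R^d$, $d=n+1\ge3$, be a smooth hypersurface of finite type: no tangent plane has contact of infinite order. Let $\nu$ be surface measure times a nonnegative $C_c^\infty$ density, and let $\nu_t$ be its image under $y\mapsto ty$. Put
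$$Tf=f*\nu,\qquad Mf=\sup_{t>0}|f*\nu_t|.$$
The flatness of $S$ can be measured by a number $h\ge2$ in three ways.

- $(F_h)$: $|\widehat\nu(\xi)|\le C|\xi|^{-1/h}$.
- $(U_h)$: $\nu\{\operatorname{dist}(\cdot,H)\le\delta\}\le C\delta^{1/h}$, uniformly over hyperplanes $H$.
- $(I_h)$: $\operatorname{dist}(\cdot,H)^{-1/p}\in L^1_{\rm loc}(S)$ for every hyperplane $H$ and every $p>h$.

Testing against the Fejér kernel shows that $(F_h)$ implies $(U_h)$. The following two conjectures date from [IS1, IS2].

**Conjecture A** (Stein for $h=2$, Iosevich–Sawyer in general). If $(F_h)$ holds, then $M$ is bounded on $L^p$ for $p>h$.

**Conjecture B** (Iosevich–Sawyer). For $p>2$, $M$ is bounded on $L^p$ for all densities if and only if $\operatorname{dist}(\cdot,H)^{-1/p}\in L^1_{\rm loc}(S)$ for every hyperplane $H$ missing the origin.

### Previous results

Iosevich and Sawyer proved the necessity in Conjecture B. Sharp maximal bounds for $p>2$ are known for the following classes, in some cases assuming that the tangent planes miss the origin:

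- hypersurfaces with a nonvanishing principal curvature [So];
- convex hypersurfaces of finite line type [IS2];
- surfaces in $\mathbb R^3$, by Ikromov, Kempe and Müller [IKM];
- hypersurfaces satisfying a Newton polyhedron condition [G1].

Hypersurfaces in $\mathbb R^4$ with vanishing Gaussian curvature are studied in [IT]. For general $S$, Oh [O] proved Conjecture A for $h=2$. For $h>2$ he obtained boundedness above a threshold that grows with the type of $S$, and the type can be of order $dh$.

For analytic $S$, Greenblatt [G2] proved that $T:L^p\to L^p_\beta$ when
$$\beta<\min\Big\{g,\ \frac{2}{\max(o(S),2)}\min\Big(\frac1p,\frac1{p'}\Big)\Big\}.$$
Here $1/g$ is the Newton distance, and $o(S)$ is the largest order of a zero of a face polynomial off the coordinate hyperplanes. In [G3] he showed that, when $h\ge d$, $(I_h)$ implies $(F_{h'})$ for all $h'>h$. Related Sobolev estimates are in [G4].

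### New results

**Theorem 1.**

(a) For every $h\ge2$ there is a polynomial graph, with tangent planes missing the origin, which satisfies $(I_h)$ and for which $M$ is unbounded on $L^p$ for all $p\le h+\frac1{27h}$. Thus Conjecture B is false for every $p>2$. For some $p>2$ it is false in $\mathbb R^9$.

(b) For arbitrarily large $h$ there is a polynomial graph satisfying $(F_h)$ such that, at $p=h+\frac1{32h}$, the bound $T:L^p\to L^p_\beta$ fails for some $\beta<1/p$.

**Theorem 2.** Assume $(U_h)$, and put $p_h=h+\min(1,7/h)$.

(a) $M$ is bounded on $L^p$ for $p>\min\{p_h,\max(h,d)\}$.

(b) Let $p_*=\min\{p_h,\max(h,2d-2)\}$. Then $T:L^p\to L^p_\beta$ for $1<p<\infty$ and $\beta<\min(1/p,1/p',1/p_*)$.

**Theorem 3.** If $S$ is real analytic and satisfies $(I_h)$, then $(U_{h'})$ holds for all $h'>\min\{h+1/h,\max(h,d)\}$. Consequently $M$ is bounded on $L^p$ for $p>\min\{h+8/h,\max(h,d)\}$.

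Let $P(h)$ be the supremum of the critical exponents of $M$ over all analytic hypersurfaces, in all dimensions, satisfying $(I_h)$. Then
$$h+\frac1{27h}\le P(h)\le h+\frac8h .$$
Theorem 1(b) shows that the correction $7/h$ in Theorem 2(b) is also of the optimal order.

In $\mathbb R^d$, Theorem 2 proves Conjecture A in the range $p>d$, and hence completely when $h\ge d$. Conjecture B also holds for $p>d$, for analytic hypersurfaces whose tangent planes miss the origin (see the end of §8). We do not settle Conjecture A in the remaining window $2<h<p\le\min(p_h,d)$.

### Method

We cut $S$ into few pieces, each with a volume $v$ and a width $w$. Condition $(U_h)$ says that $v^h\lesssim w$. If a piece behaves like a manifold of type $k$ over a range of scales of logarithmic length $l$, its width drops by at most $e^{-kl}$ across that range. Lemma 4.1 shows that this forces $v\lesssim e^{-(k-1)(k-2)l/2}$. High type can therefore be removed at a small cost, after which estimates for curves apply.

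We use theorems of Ko–Lee–Oh, Gan–Oh–Shin and Oh, stated in §§5–7. The preprint [GOS] is needed only to replace $2d-2$ by $d$ in the maximal bounds.

## 2. Proof of Theorem 1

Let $m\ge2$, let $k,L\ge4$ be even, and let $N>mk$ be a multiple of $2L$. For $x=(s,y,z_2,\dots,z_m)\in\mathbb R\times\mathbb R^b\times\mathbb R^{m-1}$ put
$$\phi(x)=\phi_0(s,y)+\sum_{j=2}^m(z_j-s^j)^k,\qquad \phi_0=s^N+(|y|^2-s^{N/L})^L .$$
The second term of $\phi_0$ is modelled on Varchenko's example [V]. The variables $z_j$ allow affine functions to cancel many Taylor coefficients of $s^N$. Let $S$ be the graph of $1+\phi$ over a small ball, with a density that is positive at $x=0$.

**Fixed hyperplanes.** Since $\phi_0\approx s^N+|y|^{2L}$, we have $|\{\phi\le\delta\}|\approx\delta^g$, where
$$g=\frac1N+\frac b{2L}+\frac{m-1}k .$$
The Hessian of $\phi$ vanishes only at $0$. Indeed, $\partial_{z_j}^2\phi=0$ forces $z_j=s^j$, and then the Hessian of $\phi_0$ must vanish. Euler's identity, applied to the derivatives of the quasihomogeneous polynomial $\phi_0$ and then to $\phi_0$ itself, gives $\phi_0=0$.

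So near any $x\ne0$, $\operatorname{dist}(\cdot,H)^{-1/p}$ is integrable for every $H$ and every $p>2$. Near $x=0$ only the tangent plane matters. Hence $(I_h)$ holds whenever $h\ge\max(2,1/g)$.

**Moving hyperplanes.** Put $\theta=\frac{N(k-1)}{k(N-m)}\in(0,1)$. For small $\delta$ set $t=\delta^{\theta/N}$ and $\tau=\delta^{(1-\theta)/(m+1)}$. Then
$$t^N\tau^{m+1}=\delta=t^{N-m}\delta^{1/k}.$$
Let $P(s)=\sum_{j\le m}c_js^j$ be the Taylor polynomial of degree $m$ of $s^N$ at $t$, so that $|c_j|\lesssim t^{N-j}$. Define the affine function $\ell(x)=c_0+c_1s+\sum_{j\ge2}c_jz_j$. Then
$$\phi-\ell=(s^N-P(s))+(|y|^2-s^{N/L})^L+\sum_{j\ge2}\big[(z_j-s^j)^k-c_j(z_j-s^j)\big].$$
Every term is $O(\delta)$ on
$$E=\big\{|s-t|\le t\tau,\ \ \big||y|^2-s^{N/L}\big|\le\delta^{1/L},\ \ |z_j-s^j|\le\delta^{1/k}\big\}.$$
Since $\delta^{1/L}\ll t^{N/L}$, we have $|E|\approx t\tau\, t^{N(b-2)/(2L)}\delta^{1/L+(m-1)/k}=\delta^q$, where
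$$q=g-(1-\theta)\Big(\frac1N+\frac{b-2}{2L}-\frac1{m+1}\Big).\tag{1}$$

The linear form $\Lambda(x,x_d)=x_d-\ell(x)+\ell(0)$ equals $1+\ell(0)+O(\delta)$ on the graph over $E$. Let $f$ be the indicator function of $\{|\Lambda|\le C\delta\}\cap B(0,C)$. If $|X|\le3$ and $\Lambda(X)/(1+\ell(0))\in[1,2]$, dilating by this ratio gives $Mf(X)\gtrsim\delta^q$. Since $\|f\|_p\approx\delta^{1/p}$, the operator $M$ is unbounded for $p<1/q$.

**Proof of (a).** The polynomial
$$s^{96}+(|y|^2-s^{16})^6+(z_2-s^2)^{28}+(z_3-s^3)^{28},\qquad y\in\mathbb R^5,$$
has $g=\frac{335}{672}<\frac12$ and $q=g-\frac1{217\cdot96}$. It gives a counterexample in $\mathbb R^9$ for $1/g<p<1/q$.

Given $h\ge2$, take $m=\lceil3h\rceil-1$, and let $k$ be the least even integer that is at least $3h(m-1)$. Then $k<9h^2$ and $G:=\frac1h-\frac{m-1}k\ge\frac2{3h}$. Take $N=2L$ and $b=\lceil GN\rceil$, so that $g\ge1/h$. As $N\to\infty$,
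$$q\longrightarrow\frac1h-\frac1k\Big(G-\frac1{m+1}\Big)<\frac1h-\frac1{27h^3}.$$
Hence $1/q>h+\frac1{27h}$ for large $N$.

**Proof of (b).** Take $m\ge7$ odd, $k=m^2-1$, $N=2L$ a large multiple of $4(m+1)$, and $b=\frac N{m+1}-2$. Use a density of the form $a_0(s,y)\prod a_1(z_j-s^j)\,dx$.

We first check $(F_h)$ for $h=1/g$. Only $|\xi_d|\approx|\xi|$ matters. In the variables $z_j-s^j$, the integral $\widehat\nu(\xi)$ factors. The last $m-1$ factors are each $O(|\xi|^{-1/k})$. In the first factor use polar coordinates in $(s,y)$. Van der Corput's lemma for the radial derivative of order $m+1$ bounds that factor by
$$\sum_{\rho\le1\ \rm dyadic}\rho^{b+1}\min\big(1,(|\xi|\rho^N)^{-1/(m+1)}\big)\lesssim|\xi|^{-(b+1)/N}.$$
This proves $(F_h)$.

For the lower bound we adapt an example from [BGHS]. Suppose $T:L^p\to L^p_\beta$ with $0<\beta<1$. Choose $R\approx1/\tau$ points $t_i\in[t,2t]$ that are $5t\tau$-separated, and construct $\ell_i,E_i$ at these points as above. For $\rho\in\mathbb R$, the functions
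$$f_i(x,x_d)=e^{i\rho(x_d-\ell_i(x))}\,\mathbf 1_{\{|x_1+t_i|\le2t\tau\}}$$
have disjoint supports, and $|Tf_i|=|J_i(x_1,\rho)|$, where
$$J_i(x_1,\rho)=\int_{|x_1+t_i-s|\le2t\tau}e^{-i\rho(\phi-\ell_i)}\,d\nu .$$
Apply the bounded operator $|\partial_d|^\beta T$ to $\sum\pm f_i$ times a smooth cutoff in $x_2,\dots,x_d$, and let the width of the cutoff tend to infinity. Khintchine's inequality gives
$$|\rho|^\beta\Big\|\Big(\sum_i|J_i|^2\Big)^{1/2}\Big\|_{L^p(dx_1)}\lesssim(Rt\tau)^{1/p}.$$
So the average of $|J_i|$ over $i$ and $|x_1|\le t\tau$ is $O(\tau^{1/2-1/p}|\rho|^{-\beta})$. For such $x_1$, the Fejér kernel gives $|E_i|\lesssim\delta\int_{|\rho|\le1/\delta}|J_i|\,d\rho$. Therefore $\delta^q\lesssim\tau^{1/2-1/p}\delta^\beta$, that is,
$$\beta\le q-\frac{1-\theta}{m+1}\Big(\frac12-\frac1p\Big).$$
As $N\to\infty$ we have $q-g\to0$, $1-\theta\to1/k$ and $h\downarrow\frac{m+1}2\ge4$. For large $N$ and $p\ge4$, the right side is therefore less than $\frac1h-\frac1{32h^3}$. This proves (b). ∎

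## 3. Semialgebraic preliminaries

Fix $p$, a small $\varepsilon>0$, and a large integer $N_*=N_*(d,p)\ge6d+1$. A set or function is called *tame* if it is semialgebraic, with complexity bounded in terms of these fixed parameters. We use quantifier elimination, cell decomposition and uniform finiteness freely; see [DM]. For their use with oscillatory integrals, compare [BGZZ].

Write $Q=(0,1)^n$. Fix a finite set $\mathcal D$ of unit vectors such that each $\partial^\alpha$ of order $j\le N_*$ is a linear combination of the $\partial_e^j$, $e\in\mathcal D$.

**Lemma 3.1.** Let $\Omega\subset Q$ be tame and $0<\eta<1/2$. Outside a set of measure $O(\eta\log^n\frac1\eta)$, $\Omega$ is a disjoint union of $O(\log^n\frac1\eta)$ sets $\psi(Q)$. Each *chart* $\psi$ is a tame $C^1$ diffeomorphism of the form
$$\psi_i(u)=a_i(u_1,\dots,u_{i-1})+u_i\,b_i(u_1,\dots,u_{i-1}),\qquad \rho_i\le b_i\le2\rho_i,$$
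with constants $\rho_i>0$. In particular $\det D\psi\approx\mu:=\prod\rho_i$. The same holds uniformly in a globally subanalytic family of sets.

*Proof.* By cell decomposition we may assume that $\Omega=\{x'\in\Omega',\ a(x')<x_n<a(x')+b(x')\}$ with $a,b\in C^1$. Discard the part where $b<\eta$, split $\Omega'$ according to the dyadic size of $b$, and use induction on $n$. ∎

Let $K\ge1$. An *exceptional set* is a closed tame set of measure $O(1/K)$.

**Lemma 3.2.** Outside an exceptional set, a tame function $g$ on $Q$ is smooth and satisfies $|\partial^\alpha g|\le K^{|\alpha|}|g|$ for $|\alpha|\le N_*$.

*Proof.* By iteration and Fubini's theorem, it suffices to treat one derivative in one variable. The set where $|g'|>K|g|$ consists of $O(1)$ points and $O(1)$ intervals on which $g$ is smooth and nonzero. Rescale such an interval $I$ to $(0,1)$, so that $|g'/g|>K':=K|I|$. We must show that $K'\lesssim1$.

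There is a nontrivial relation $\sum a_j(s)g(s)^j=0$ with polynomial coefficients, all degrees being bounded. Choose a subinterval of length $\gtrsim1$ at distance $\gtrsim1$ from the complex zeros of the nonzero $a_j$. There $|a_j'/a_j|\lesssim1$. At each point of this subinterval, two nonzero terms of the relation have comparable moduli. If $K'$ is large, the logarithm of the ratio of any two such moduli has derivative at least $K'/2$ in absolute value. So they are comparable only on a set of measure $O(1/K')$. Hence $K'\lesssim1$. ∎

**Lemma 3.3.** Let $F:Q\to\mathbb R^d$ be tame. Outside an exceptional set, for all $\xi\in\mathbb R^d$ and $1\le|\gamma|\le N_*$,
$$K^{-|\gamma|}|\xi\cdot\partial^\gamma F|\le C(d,N_*)\max_{1\le|\alpha|\le d}K^{-|\alpha|}|\xi\cdot\partial^\alpha F|.$$

*Proof.* This is a quantitative form of Pólya's factorization of differential operators. Fix $e\in\mathcal D$ and put $[g]_l=\max_{0\le j\le l}K^{-j}|\partial_e^jg|$. We claim that, for tame $g_1,\dots,g_m$ and outside an exceptional set, every linear combination $g$ satisfies $[g]_{N_*}\lesssim[g]_{m-1}$.

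For $m=1$ this is Lemma 3.2. In general, apply that lemma to $g_m$. Near a nonexceptional point, either $g_m$ vanishes identically and can be dropped, or $g_m\neq0$. In the second case Leibniz's rule gives $[g]_l\approx|g_m|\,[g/g_m]_l$ for $l\le N_*$. The function $\partial_e(g/g_m)$ is a linear combination of the $m-1$ functions $\partial_e(g_i/g_m)$, so the claim follows by induction.

Apply the claim to $g_i=\partial_eF_i$, $1\le i\le d$, for each $e\in\mathcal D$. ∎

## 4. High type forces small volume

Let $\Gamma(x)=x^0+(x,\phi(x))$, where $\phi$ is a polynomial of bounded degree and $|\Gamma|\lesssim1$ on $\Omega$. Let $\psi$ be a chart and put $F=\Gamma\circ\psi$. For a set $A$ of $d$ multi-indices of orders between $1$ and $d$, define
$$W_A=\det(\partial^\alpha F)_{\alpha\in A},\qquad |A|=\sum_{\alpha\in A}|\alpha|.$$
Put $r_0=c/K$, where $c=c(d,N_*)$ is small. Let $Z$ be the union of the exceptional set of Lemma 3.3 for $F$ and those of Lemma 3.2 for the components of $F$, the $W_A$, and finitely many functions $W^s$ defined in §6.

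Let $G$ be the set of points of $Q$ at $\ell^\infty$-distance more than $1/K$ from $Z\cup\partial Q$. Then $G$ is tame and
$$|Q\setminus G|\lesssim1/K.\tag{2}$$
Indeed, a tame set meets each line in $O(1)$ intervals, so thickening it by $1/K$ in one coordinate direction adds measure $O(1/K)$.

Tile $\mathbb R^n$ by cubes $B$ of side $r_0$, and call $B$ *good* if it meets $G$. Fix a good cube, with centre $u_B$. Then $4B\subset Q\setminus Z$, and each $|W_A|$ and $|W^s|$ varies by a factor of at most $2$ on $4B$. For $u\in4B$ and $0<r\le r_0$, put
$$\|\xi\|_{u,r}=\max_{1\le|\alpha|\le d}r^{|\alpha|}|\xi\cdot\partial^\alpha F(u)|.$$
Lemma 3.3 gives
$$r^{|\gamma|}|\xi\cdot\partial^\gamma F(u)|\le Cc\,\|\xi\|_{u,r}\le\|\xi\|_{u,r}\qquad(d<|\gamma|\le N_*).\tag{3}$$
By Gronwall's inequality,
$$\|\xi\|_{u,r}\approx\|\xi\|_{u',r}\qquad(u,u'\in4B,\ |u-u'|\lesssim r).\tag{4}$$
Define the *volume* and *width* of $B$ by
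$$v=|\psi(B)|\approx\mu r_0^n,\qquad w=\min_{|\xi|=1}\|\xi\|_{u_B,r_0}.$$
By (4), $F(B)$ lies within $O(w)$ of a hyperplane. By Lemma 3.2, $\|\xi\|_{u,r_0}\lesssim|\xi|$.

Put $\kappa_J=\frac{2(J+1)}{J(J-1)}$ for $2\le J<d$, and $\kappa_d=0$.

**Lemma 4.1.** Suppose $w>0$.

(a) For all $u\in4B$ and $0<r\le r_0$, we have $\|\xi\|_{u,r}\gtrsim(r/r_0)^2\,vw|\xi|$.

(b) For $2\le J\le d$ there are $r\in(0,r_0]$ and a set $A$ of $d$ multi-indices of order at most $J$ such that, on $4B$,
$$\|\xi\|_{u,r}\approx\max_{\alpha\in A}r^{|\alpha|}|\xi\cdot\partial^\alpha F(u)|\gtrsim v^{\kappa_J}w|\xi|.$$

*Proof.* For each $j$ choose $A_j$ maximizing $|W_A(u_B)|$ subject to $|A|=j$, and put
$$\Delta(r)=\max_j r^j|W_{A_j}(u_B)|>0.$$
Let $I_j$ be the set of $r\in(0,r_0]$ at which the $j$-th term is at least $4d$ times every other term. The $I_j$ are disjoint, relatively closed intervals. Their complement consists of $O(1)$ intervals of bounded logarithmic length. By Cramer's rule,
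$$\|\xi\|_{u,r}\approx\max_{\alpha\in A_j}r^{|\alpha|}|\xi\cdot\partial^\alpha F(u)|\qquad(r\in I_j,\ u\in4B).\tag{5}$$
Let $k_j$ be the largest order occurring in $A_j$. Only $d-1$ multi-indices have order one, so $k_j\ge2$.

*Step 1: if $I_j\ne\emptyset$, every order $1,\dots,k_j$ occurs in $A_j$.* Suppose instead that $\alpha=\beta+e_i\in A_j$, where $\beta\neq0$ and no element of $A_j$ has order $|\beta|$. Fix $r\in I_j$ and put $V_\gamma=r^{|\gamma|}\partial^\gamma F$. Write $V_\beta=\sum_{\gamma\in A_j}c_\gamma V_\gamma$. Each coefficient has the form
$$c_\gamma=\pm\, r^{|A'|-j}\,W_{A'}/W_{A_j}\qquad\text{with }|A'|\ne j.$$
At $u_B$ we therefore have $|c_\gamma|\le\frac1{4d}$ and $|r\partial_ic_\gamma|\le2rK|c_\gamma|\le\frac1{4d}$. Applying $r\partial_i$ gives
$$V_\alpha=\sum_{\gamma\in A_j}\big((r\partial_ic_\gamma)V_\gamma+c_\gamma V_{\gamma+e_i}\big).$$
Let $\xi$ be dual to $V_\alpha(u_B)$ in the basis $(V_\gamma(u_B))_{\gamma\in A_j}$. Cramer's rule gives $\|\xi\|_{u_B,r}=1$. Together with (3), this gives $|\xi\cdot V_{\gamma+e_i}(u_B)|\le1$. Pairing the last identity with $\xi$ yields $1\le\frac{d+1}{4d}$, a contradiction.

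It follows that $j\ge\frac12k_j(k_j+1)+d-k_j$, or equivalently
$$j-n-k_j\ge\tfrac12(k_j-1)(k_j-2).\tag{6}$$

*Step 2: the volume bound.* Fix $r\le r_0$, and let $l_j$ be the logarithmic length of $I_j\cap[r,r_0]$. Then $r\approx r_0e^{-\sum l_j}$. By (4) and (5),
$$\|\xi\|_{u,r}\gtrsim e^{-\sum k_jl_j}\,w|\xi|\qquad(u\in4B).\tag{7}$$
The vectors $r_0^{|\alpha|}\partial^\alpha F(u_B)$ are bounded and lie within $w$ of a hyperplane through $0$. Hence $\Delta(r_0)\lesssim w$, and so
$$\Delta(r)\lesssim we^{-\sum jl_j}.$$
On the other hand, $|\partial_1F\wedge\dots\wedge\partial_nF|\ge\mu$. Apply (7) at $u_B$ to the unit normal of these $n$ vectors, and use sets $A=\{e_1,\dots,e_n,\alpha\}$. This gives
$$\Delta(r)\gtrsim\mu r^nwe^{-\sum k_jl_j}\approx vw\,e^{-\sum(n+k_j)l_j}.$$
Comparing the two bounds and using (6), we obtain
$$\exp\Big(\sum_j\tfrac12(k_j-1)(k_j-2)\,l_j\Big)\lesssim\frac1v.\tag{8}$$

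*Step 3: conclusion.* For integers $k\ge2$ we have $k-2\le\frac12(k-1)(k-2)$. So (7) and (8) give (a).

By (8), the $I_j$ with $k_j>2$ have finite total logarithmic length. Hence there is a largest $r$ lying in some $I_j$ with $k_j\le J$. For this $r$, only indices with $J<k_j\le d$ contribute to (7). For them, $k_j\le\kappa_J\cdot\frac12(k_j-1)(k_j-2)$. Now (5), (7) and (8) give (b). ∎

## 5. The fixed-time estimate on a good cube

Write $\|\cdot\|_{M_p}$ for the Fourier multiplier norm. Let $\chi_\lambda=\chi(\cdot/\lambda)$, $\lambda\in2^{\mathbb Z}$, be a Littlewood–Paley partition of unity.

**Theorem** (Ko–Lee–Oh [KLO, §4], the fixed-time counterpart of their Theorem 2.2). Let $2\le J\le D$. Let $\gamma:[-1,1]\to\mathbb R^D$ satisfy $\|\gamma\|_{C^{3D+1}}\lesssim1$ and $|\gamma'\wedge\dots\wedge\gamma^{(J)}|\gtrsim1$. Let $\mathfrak a(s,\xi)$ have bounded derivatives and be supported where $|s|<1$, $|\xi|\approx1$ and $\sum_{j=1}^J|\xi\cdot\gamma^{(j)}(s)|\gtrsim1$. Then, for $p>2J-2$,
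$$\Big\|\int e^{-i\xi\cdot\gamma(s)}\mathfrak a(s,\xi/\Lambda)\,ds\Big\|_{M_p}\lesssim\Lambda^{-1/p+\varepsilon},$$
with a constant depending only on $D,p,\varepsilon$ and the stated bounds.

**Lemma 5.1.** Let $2\le J\le d$ and $p>2J-2$. Suppose $\Phi:[-1,1]^n\to\mathbb R^d$ satisfies $\|\Phi\|_{C^{N_*}}\lesssim1$ and $\max_{1\le|\alpha|\le J}|\xi\cdot\partial^\alpha\Phi(0)|\gtrsim|\xi|$. There is $c_1\gtrsim1$ such that, for every tame $b$ supported in $[-c_1,c_1]^n$ with $|b|\le1$,
$$\Big\|\chi_\Lambda(\xi)\int e^{-i\xi\cdot\Phi(y)}b(y)\,dy\Big\|_{M_p}\lesssim\Lambda^{-1/p+\varepsilon}.$$

*Proof.* Split $\chi$ into $O(1)$ pieces $\chi'$ with small supports. For each piece there is $e\in\mathcal D$ such that $\sum_{j=1}^J|\xi\cdot\partial_e^j\Phi(y)|\gtrsim1$ for $\xi\in\operatorname{supp}\chi'$ and small $y$. On each line parallel to $e$, the function $b$ has variation $O(1)$. It is therefore a superposition of indicator functions of intervals, with total weight $O(1)$. So it suffices to bound
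$$\chi'(\xi/\Lambda)\int_Ie^{-i\xi\cdot\gamma(s)}ds,$$
where $\gamma$ is the restriction of $\Phi$ to such a line and $I$ is a short interval.

Replace $\gamma$ by $(\gamma,s,\dots,s^J)$, and multiply $\chi'$ by a narrow bump at the origin in the new frequency variables. By de Leeuw's restriction theorem it suffices to bound the new multiplier. Thus we may assume $|\gamma'\wedge\dots\wedge\gamma^{(J)}|\gtrsim1$.

Decompose $\mathbf 1_I$ into smooth Whitney bumps, with $O(1)$ bumps of each small dyadic length $\tau$. Consider one centred at $s_0$. Let $R$ be the linear map that multiplies $\gamma^{(j)}(s_0)$ by $\tau^j$ for $j\le J$, and equals $\tau^J$ on the orthogonal complement of these vectors. Then, in $C^{N_*}[-1,1]$,
$$R^{-1}\big(\gamma(s_0+\tau s)-\gamma(s_0)\big)=\sum_{j=1}^J\frac{s^j}{j!}\gamma^{(j)}(s_0)+O(\tau).$$
On the support of $\chi'(\cdot/\Lambda)$, the vector $\eta=R^{T}\xi$ satisfies
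$$|\eta|\approx\sum_{j=1}^J|\eta\cdot\gamma^{(j)}(s_0)|\gtrsim\tau^J\Lambda.$$
Insert a smooth cutoff to this cone, decompose dyadically in $|\eta|$, and apply the Ko–Lee–Oh theorem. The bump contributes $O(\tau(\tau^J\Lambda)^{-1/p+\varepsilon})$; this bound is trivial if $\tau^J\Lambda\lesssim1$. Since $p>J$, we can sum over $\tau$. ∎

Let $\nu_B$ be the image under $\Gamma$ of Lebesgue measure on $\psi(B\cap G)$. Its mass is at most $v$.

**Proposition 5.2.** Let $w>0$ and $\lambda\ge2$. Then
$$\|\chi_\lambda\widehat{\nu_B}\|_{M_p}\lesssim\lambda^\varepsilon\, v\,(v^\kappa w\lambda)^{-1/p}$$
in each of two cases: (i) $\kappa=1$ and $p\ge2$; (ii) $\kappa=\kappa_J$ and $p>2J-2$.

*Proof.* We may assume $v^\kappa w\lambda\ge1$.

(i) Let $|\xi|\approx\lambda$ and $r=r_0(vw\lambda)^{-1/2}$. By Lemma 4.1(a), $B\cap G$ splits into $O(1)$ tame sets, on each of which $|\partial_e^j(\xi\cdot F)|\gtrsim r^{-j}$ for a fixed $e\in\mathcal D$ and $1\le j\le d$. A line parallel to $e$ meets such a set in $O(1)$ intervals on which $\partial_e(\xi\cdot F)$ and $\det D\psi$ are monotone. Van der Corput's lemma gives
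$$|\widehat{\nu_B}(\xi)|\lesssim\mu r_0^{n-1}r\approx v(vw\lambda)^{-1/2}.$$
Interpolate with the $L^\infty$ operator bound $O(v)$.

(ii) Take $r$ and $A$ from Lemma 4.1(b). Tile $B$ by cubes whose side is a small fixed multiple of $r$, up to a factor of $2$. For a cube with centre $u$, let $L$ be the matrix with columns $r^{|\alpha|}\partial^\alpha F(u)$, $\alpha\in A$. By (3), (4) and Lemma 4.1(b), the map
$$\Phi(y)=L^{-1}\big(F(u+ry)-F(u)\big)$$
satisfies the hypotheses of Lemma 5.1. Moreover $|L^T\xi|\gtrsim v^\kappa w\lambda$ on $\operatorname{supp}\chi_\lambda$. Summing Lemma 5.1 over dyadic $\Lambda\gtrsim v^\kappa w\lambda$, the cube contributes $O(\mu r^n(v^\kappa w\lambda)^{-1/p+\varepsilon})$. Sum over the $O((r_0/r)^n)$ cubes, and recall that $v,w\lesssim1$. ∎

## 6. The maximal estimate on a good cube

**Theorem** (Gan–Oh–Shin [GOS, Theorem 1.1]). If $\gamma:[-1,1]\to\mathbb R^d$ is smooth and $\det(\gamma',\dots,\gamma^{(d)})\ne0$, then the maximal average over the dilates of $\gamma$, with any cutoff in $C_c^\infty(-1,1)$, is bounded on $L^p$ for $p>d$.

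We need a uniform version for curves far from the origin. Put $\omega_\lambda(x)=\lambda^d(1+\lambda|x|)^{-d-1}$ and $\tilde g=|g|*\omega_\lambda$. For an interval $I_0$, let
$$M_\gamma g(x)=\sup_{1\le t\le2}\int_{I_0}|g(x-t\gamma(s))|\,ds.$$

**Lemma 6.1.** Let $p>d$. There are an interval $I_0\subset(-1,1)$, an integer $N_0$, and a $C^{N_0}[-1,1]$-neighbourhood $\mathcal U$ of $\gamma_0(s)=(s,\dots,s^d)$, such that
$$\|M_{\gamma+b}\,\tilde g\|_p\lesssim\big((1+|b|)\log\lambda\big)^{1/p}\|g\|_p$$
for all smooth $\gamma\in\mathcal U$, all $b\in\mathbb R^d$ and all $\lambda\ge2$.

*Proof.* By Marcinkiewicz interpolation with $L^\infty$, it suffices to prove the weak-type bound for each $p>d$.

First, there are $I_0,N_0,\mathcal U$ such that $\|M_\gamma\|_{p\to p}$ is bounded over smooth $\gamma\in\mathcal U$. Otherwise, take intervals $I_j\subset(-\frac12,\frac12)$ and disjointly supported cutoffs $\varphi_j$ equal to $1$ on $I_j$. We could choose $\gamma_j$ whose maximal operator over $I_j$ has norm exceeding $j$, with $\|\varphi_j(\gamma_j-\gamma_0)\|_{C^{j+d}}$ as small as we please. The curve $\gamma_0+\sum\varphi_j(\gamma_j-\gamma_0)$ would contradict the Gan–Oh–Shin theorem. After shrinking $\mathcal U$, the bound also holds for $\gamma+\theta$ with $\theta$ in a small ball.

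Next we use Kaufman's projection argument; compare [H]. Let $X$ be a set of finite measure on which $M_{\gamma+b}\tilde g>\alpha$, and choose a measurable dilation $t(x)$ realizing this inequality. Put $z(x)=(x-t(x)b,\,t(x))$ and $\pi_\theta(y,t)=y+t\theta$. Define
$$D_\theta(y)=\lambda^d\big|\{x\in X:|\pi_\theta z(x)-y|\le1/\lambda\}\big|.$$
Then $\int D_\theta\approx|X|$. The function $\tilde g$ is essentially constant at scale $1/\lambda$, so $M_{\gamma+\theta}\tilde g\gtrsim\alpha$ wherever $D_\theta>0$. Hence $|\{D_\theta>0\}|\lesssim\alpha^{-p}\|g\|_p^p$.

The set of admissible $\theta$ with $|\pi_\theta(z-z')|\le2/\lambda$ has measure $O((1+\lambda|z-z'|)^{-d})$, and it is empty unless $|z-z'|\lesssim1$. Also $|\{x:|z(x)-z'|\le\rho\}|\lesssim(1+|b|)\rho^d$. Summing over dyadic $\rho$ gives
$$\iint D_\theta^2\,dy\,d\theta\lesssim(1+|b|)\,|X|\log\lambda.$$
By Cauchy–Schwarz, $|X|\lesssim(1+|b|)(\log\lambda)\,\alpha^{-p}\|g\|_p^p$. ∎

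From now on take $N_*\ge N_0$. For a measure $\rho$, write $\mathcal M_\lambda[\rho]f=\sup_{1\le t\le2}|f*\check\chi_\lambda*\rho_t|$.

**Proposition 6.2.** If $p>d$ and $w>0$, then $\|\mathcal M_\lambda[\nu_B]\|_{p\to p}\lesssim\lambda^\varepsilon vw^{-1/p}$.

*Proof.* Let $\zeta(s)=(s,s^{d+1},\dots,s^{(d+1)^{n-1}})$, and fix a set $\Sigma\subset[-1,1]$ of $d^2(d+1)^n$ points. The functions mentioned in §4 are, for $s\in\Sigma$,
$$W^s(u)=\det\Big(\partial_\sigma^jF\big(u+r_0(\zeta(\sigma)-\zeta(s))\big)\big|_{\sigma=s}\Big)_{j=1}^d .$$
Let $L$ be a matrix of largest absolute determinant whose columns are among the $r_0^{|\alpha|}\partial^\alpha F(u_B)$, $1\le|\alpha|\le d$. Put $\Phi(y)=L^{-1}(F(u_B+r_0y)-F(u_B))$.

By (3) and (4), $\Phi$ is bounded in $C^{N_*}([-2,2]^n)$, and $\Phi=P+O(c)$ in $C^d$, where $P$ is its Taylor polynomial of degree $d$. The vectors $\partial^\alpha P(0)$ have entries bounded by $1$ and include the standard basis. Thus $P$ ranges over a compact family depending only on $d$.

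Composition with $\zeta$ sends distinct monomials of degree at most $d$ to distinct powers of $s$. So the components of $(P\circ\zeta)'$ are linearly independent, and their Wronskian is a nonzero polynomial of degree less than $\#\Sigma$. By compactness it is bounded below at some $s\in\Sigma$. If $c$ is small, it follows that $|W^s|\gtrsim|\det L|$ at $u_B+r_0\zeta(s)$, and hence throughout $4B$.

Therefore the curves
$$\sigma\mapsto\Phi\big(y+\zeta(\sigma)-\zeta(s)\big),\qquad y\in[-1,1]^n,\quad|\sigma-s|\le c_2,$$
are uniformly nondegenerate. If $c_2$ is small, Taylor's formula shows that each is contained in an affine image of $\gamma|_{I_0}$ for some $\gamma\in\mathcal U$. These affine maps and their inverses are uniformly bounded.

After the change of variables $L^{-1}$, the measure $\nu_B$ is dominated by $Cv$ times the average over $y$ of the measures $d\sigma$ on these curves, translated by $L^{-1}F(u_B)=O(1/w)$. The function $g=(f*\check\chi_\lambda)\circ L$ has frequencies $O(\lambda)$, so $|g|\lesssim\tilde g$. Lemma 6.1 completes the proof. ∎

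## 7. Proof of Theorem 2

After a partition of unity and a linear change of variables, $\nu$ is the image of $a(x)\,dx$ under $\Gamma(x)=x^0+(x,\phi(x))$, where $0\le a\in C_c^\infty(Q)$. Let $\lambda\ge2$, and put $K=\lambda^\varepsilon$, $\eta=\lambda^{-d-2}$ and $D=\lceil(d+2)/\varepsilon\rceil$.

Call an error *negligible* if it changes $\check\chi_\lambda*\nu_t$ by $O(\lambda^{-1}(1+|x|)^{-d-1})$, uniformly for $t\in[1,2]$. Removing mass $O(\lambda^{-d-1})$ is negligible, and so is moving points by $O(\eta)$.

**Decomposition.** Cut $Q$ into $O(K^n)$ cubes $Q'$ of side at most $1/K$, and treat each separately. On $Q'$, replace $\phi$ and $a$ by their Taylor polynomials $\phi',a'$ of degree $D$. The errors are $O(\eta)$, and
$$a=\int_{C\eta}^{C}\mathbf 1_{\Omega_\omega}\,d\omega+O(\eta),\qquad\Omega_\omega=\{x\in Q':a'(x)>\omega\}.$$
Here $\Omega_\omega$ is tame and $a\ge\omega/2$ on it.

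Apply Lemma 3.1 to $\Omega_\omega$, and apply §4, with $\phi'$, to each chart. By (2), the leftover set $\psi(Q\setminus G)$ is tame and has measure $O(|\psi(Q)|/K)$. Repeat the construction on each leftover set, for $D$ rounds in all. The complexities remain bounded, because $D$ does not depend on $\lambda$. This partitions $\Omega_\omega$ into $O(K^n\log^C\lambda)$ sets $\psi(B\cap G)$ and a negligible set.

For each good cube, $(U_h)$ gives
$$\omega v\lesssim(w+\eta)^{1/h}.\tag{9}$$

**The Sobolev estimate.** Let $(\kappa,p)$ be as in Proposition 5.2, with $p\ge h+\kappa$. If $w\le1/\lambda$, then (9) shows that $\omega\nu_B$ has mass $O(\lambda^{-1/p})$. Otherwise $w\gtrsim(\omega v)^h$, and since $v\gtrsim\omega v$,
$$\omega\|\chi_\lambda\widehat{\nu_B}\|_{M_p}\lesssim\lambda^{-1/p+\varepsilon}(\omega v)^{1-(h+\kappa)/p}\lesssim\lambda^{-1/p+\varepsilon}.$$
Sum over $B$ and $Q'$ and integrate in $d\omega/\omega$. The total loss is $O(\lambda^{(2n+2)\varepsilon})$. As $\varepsilon$ is arbitrary,
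$$\|\chi_\lambda\widehat\nu\|_{M_p}\lesssim_\varepsilon\lambda^{-1/p+\varepsilon}.\tag{10}$$

The admissible exponents are as follows.

- Case (i) gives $p\ge h+1$.
- Case (ii) with $J=d$ gives $p>\max(h,2d-2)$.
- If $7\le h<2d-2$, take $J=\lfloor h/2\rfloor+1$. Then $4\le J<d$, $2J-2\le h$, and $h\kappa_J<4\frac{J+1}{J-1}<7$. This gives $p>h+7/h$.

So (10) holds for all finite $p>p_*$. Part (b) follows by summation, duality and interpolation.

**The maximal estimate.** The Sobolev inequality in $t$ gives the standard bound
$$\|\mathcal M_\lambda[\rho]\|_{p\to p}\lesssim\lambda^{1/p}\max\|\chi_{\lambda'}\widehat{\rho'}\|_{M_p},\tag{11}$$
where the maximum is over $\lambda'\approx\lambda$ and $\rho'\in\{\rho,y_1\rho,\dots,y_d\rho\}$. The measure $y_i\nu=(C+y_i)\nu-C\nu$ is a difference of two measures to which (10) applies. Therefore, for $p>p_*$,
$$\|\mathcal M_\lambda[\nu]\|_{p\to p}\lesssim_\varepsilon\lambda^\varepsilon.\tag{12}$$

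The same decomposition gives (12) for $p>\max(h,d)$. Cubes with $w\le1/\lambda$ are handled by (11) and their mass. For the others, Proposition 6.2 and (9) give
$$\omega\|\mathcal M_\lambda[\nu_B]\|_{p\to p}\lesssim\lambda^\varepsilon(\omega v)^{1-h/p}\lesssim\lambda^\varepsilon.$$

Finally we use Oh's theorem [O, Theorem 1.3]. It states that, for a hypersurface of finite type and all sufficiently large $p$, the map $f\mapsto f*\nu_t(x)$, cut off smoothly to $t\approx1$, is bounded from $L^p(\mathbb R^d)$ to $L^p_{2/p-\varepsilon}(\mathbb R^{d+1})$. Hence $\|\mathcal M_\lambda[\nu]\|_{p\to p}\lesssim\lambda^{-1/p+2\varepsilon}$ for those $p$.

Interpolating with (12) gives a bound $\lambda^{-c(p)}$, with $c(p)>0$, for every finite $p$ in the range of part (a). Since $\sum_\lambda\|f*\check\chi_\lambda\|_p^p\lesssim\|f\|_p^p$ for $p\ge2$, rescaling and summing over the dyadic ranges of $t$ controls all frequencies above $1/t$. The lower frequencies are controlled by the Hardy–Littlewood maximal function. This proves (a). ∎

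## 8. Proof of Theorem 3

We may assume that $S$ is the graph of a function $\phi$ analytic near $[0,1]^n$. For affine $\ell$, put
$$E(\ell,\delta)=\{x\in Q:|\phi(x)-\ell(x)|\le\delta\}.$$
After increasing $h$ by an arbitrarily small amount, $(I_h)$ gives
$$|E(\ell,\delta)|\le C_\ell\,\delta^{1/h}.\tag{13}$$
It suffices to consider $\ell$ in a bounded set, since the other hyperplanes are uniformly transversal to $S$ or far from it. Put $h_1=\min\{h+1/h,\max(h,d)\}$ and fix a rational $q\in(0,1/h_1)$. We show that $|E(\ell,\delta)|\lesssim\delta^q\log^n(1/\delta)$ uniformly.

**Reduction to an arc.** Let $\mathcal X$ be the set of $(\ell,\delta)$, $0<\delta<1/2$, for which there are $\rho_i>0$ with $\prod\rho_i\ge\delta^q$ and the following property. There is an interval of length $\rho_1$ such that for each $x_1$ in it there is an interval of length $\rho_2$ such that for each $x_2$ in it, and so on, we have $x\in E(\ell,\delta)$.

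The set $\mathcal X$ is globally subanalytic. On $\mathcal X$ we have $|E(\ell,\delta)|\ge\delta^q$. Off $\mathcal X$, Lemma 3.1 with $\eta=\delta$ gives the desired bound. So it suffices to show that $\delta$ is bounded below on $\mathcal X$.

If not, curve selection gives an analytic arc $(\ell_t,\delta_t)$ that lies in $\mathcal X$ for small $t>0$ and has $\delta_0=0$. By (13), $\ell_t$ is not constant. Gaussian elimination gives
$$\ell_t-\ell_0=\sum_{i=1}^mb_i(t)f_i,\qquad b_i(t)=t^{a_i}(1+O(t)),\qquad0<a_1<\dots<a_m,$$
where the $b_i$ are analytic, the affine functions $f_i$ are linearly independent, and $m\le d$. With $\partial=t\,\frac{d}{dt}$,
$$\partial^j\ell_t(x)=\sum_i\big(a_i^j+O(t)\big)\,t^{a_i}f_i(x)\qquad(j\ge1).\tag{14}$$

Fix a small $\tau$, and let $\delta=\max_{[\tau,2\tau]}\delta_t$. The set of $(t,x)\in[\tau,2\tau]\times Q$ with $|\phi(x)-\ell_t(x)|\le\delta$ has $\frac{dt}t\,dx$-measure $\gtrsim\delta^q$. By pigeonholing, it has a subset $\mathcal E$ of measure $V\gtrsim\delta^q/\log^2(1/\delta)$ on which
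$$1+\max_i\frac{\tau^{a_i}|f_i(x)|}\delta\approx\Lambda,\qquad 1+\max_{1\le j\le m}\Big(\frac{|\partial^j\ell_t(x)|}\delta\Big)^{1/j}\approx R,$$
for some numbers $\Lambda,R\ge1$. We prove $V\lesssim\delta^{1/h_1}$, which is a contradiction as $\tau\to0$.

**First bound.** On $\mathcal E$ we have $|\phi-\ell_0|\lesssim\Lambda\delta$. For fixed $x$, the one-dimensional sublevel set estimate, applied on boundedly many intervals, shows that the $t$-section of $\mathcal E$ has measure $O(1/R)$. By (13) for $\ell_0$,
$$V\lesssim R^{-1}(\Lambda\delta)^{1/h}.\tag{15}$$
Inverting the Vandermonde system (14) gives $\Lambda\lesssim R^m\le R^d$. Since $\Lambda\delta\lesssim1$, it follows that $V\lesssim\delta^{1/\max(h,d)}$. This recovers the threshold of [G3].

**Second bound.** We claim that, for each fixed $k$,
$$V\lesssim\prod_{j=1}^k\frac{R^j}{\Lambda}.\tag{16}$$
The factors increase with $j$, and those that are $\gtrsim1$ may be dropped. So we may assume $\Lambda\ge CR^k$ with $C$ large, which forces $k<m$.

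Solve the first $k$ equations (14) for $t^{a_i}f_i(x)$, $i\le k$, at a point of $\mathcal E$. This gives $\Lambda\delta\lesssim R^k\delta+\tau^{a_{k+1}}$. Hence $\tau^{a_j}\gtrsim\Lambda\delta$ for all $j\le k$.

Now fix $t$. Pass from $x$ to the points $(x_0,x_0x)\in\mathbb R^d$ with $1\le x_0\le2$, so that affine functions become linear forms. Complete $f_1,\dots,f_k$ to a linear coordinate system and fix the other coordinates. By (14), the conditions $|\partial^j\ell_t|\lesssim\delta R^j$, $j\le k$, confine $(f_1,\dots,f_k)$ to a set of volume
$$\lesssim\prod_{j\le k}\delta R^j\tau^{-a_j}\lesssim\prod_{j\le k}R^j/\Lambda.$$
This proves (16).

Take $k=\lceil h\rceil$. Since $(k+1)/2\le h$ and $V\le1$, (16) gives $V^{1/h}\le V^{1/k}\lesssim R^h/\Lambda$. Multiplying by the $h$-th power of (15) gives $V^{h+1/h}\lesssim\delta$.

This proves $(U_{h'})$ for $h'>h_1$. The maximal bound follows from Theorem 2. ∎

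**Conjecture B for $p>d$.** Suppose $S$ is analytic, its tangent planes miss the origin, and the condition in Conjecture B holds for some $p>d$. For exponents above $2$, integrability can fail only for planes tangent at points where the Hessian of $\phi$ vanishes. The tangent plane is constant on each component of this analytic set, so locally there are finitely many such planes. For each of them, integrability is an open condition on the exponent, by resolution of singularities. Hence $(I_h)$ holds near the support of the density for some $h<p$, and Theorem 3 applies.
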